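\documentclass[12pt]{article}

\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\calK{\mathcal{K}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\End}{End}

\title{Tame Galois realizations of $\Sp_{2g}(\F_{\ell})$ over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

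\begin{abstract}
Let $\ell$ be an odd prime. We prove that every group between
$\Sp_{2g}(\F_\ell)$ and $\GSp_{2g}(\F_\ell)$ is the Galois group of
infinitely many tamely ramified extensions of $\Q$, provided that
$g\geq 4$, or that $g=2$ and $\ell\equiv 7\pmod{12}$. The completions
at any finite set of primes $p$ can be required to be
$\Q_p(\zeta_\ell)$. For $g\geq4$ the representations come from an
explicit family of elliptic surfaces, twisted by a binary tetrahedral
cover of the line. We control the ramification by means of a
degeneration in which the cohomology splits into powers of the
cyclotomic character.
\end{abstract}

\section{Introduction}

Which finite groups are quotients of
$G_\Q=\Gal(\overline{\Q}/\Q)$, and what ramification can the
corresponding number fields be made to have? The first question is the
Inverse Galois Problem. A basic form of the second goes back to Birch
\cite{Birch}.

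\begin{prob}[Tame Inverse Galois Problem]\label{Birch}
Realize a given finite group as the Galois group of an extension of
$\Q$ in which no prime is wildly ramified.
\end{prob}

For a linear group over $\F_\ell$ one looks for a Galois representation
that has this group as its image and kills all the wild inertia groups.
The main difficulty lies at the prime $\ell$. Using the $\ell$-torsion
of abelian varieties, Arias-de-Reyna and Vila solved Problem
\ref{Birch} for $\GL_2(\F_\ell)$ in \cite{AV09}, and for
$\GSp_4(\F_\ell)$ with $\ell\geq5$ in \cite{AV}. Arias-de-Reyna and
Kappen \cite{AK} treated $\GSp_{2g}(\F_\ell)$ over suitable number
fields. Over $\Q$, Bisatt and Dokchitser \cite{BD} obtained this group
under a hypothesis of Goldbach type, and Bisatt (Theorem 1.3 of
\cite{Bisatt}) obtained it for all $g$ and all odd $\ell$.

In all these constructions the multiplier is the mod $\ell$ cyclotomic
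character $\chi$. Twisting changes the multiplier by a square. It
therefore yields the groups between $\Sp_{2g}(\F_\ell)$ and
$\GSp_{2g}(\F_\ell)$ that have odd index in the latter, but none of
even index. In particular it yields neither $\Sp_{2g}(\F_\ell)$ nor
$\PSp_{2g}(\F_\ell)$. With no condition on the ramification, projective
symplectic groups whose rank is large compared with the field are
realized in \cite{TV} and \cite{DR}, and $\PSp_4(\F_\ell)$ is realized
for all $\ell\geq5$ in \cite{Zywina}.

Here we solve Problem \ref{Birch} for \emph{all groups between
$\Sp_{2g}(\F_\ell)$ and $\GSp_{2g}(\F_\ell)$, for every $g\geq4$ and
every odd prime $\ell$}. In the case $g=2$ of \cite{AV} we do the same
for $\ell\equiv7\pmod{12}$. Moreover, the completion at each prime $p$
of a given finite set can be taken to be $\Q_p(\zeta_\ell)$ (see
Theorem \ref{Main}). The cases that we do not reach are listed in
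Remark \ref{Open}.

Our representations are the groups
$H^1(\PP^1_{\overline\Q},j_*(E[\ell]\otimes W))$, where $E$ is an
elliptic curve over $\Q(x)$ and $W$ is a two-dimensional representation
with image $\SL_2(\F_3)$. Without $W$, these are orthogonal
representations of the kind studied by Hall \cite{Hall} and used by
Zywina \cite{Zywina}. They come from even weight, so that their
multiplier is trivial, and the factor $W$ makes them symplectic. The
point of the construction is that, at a boundary point of the family,
$W$ becomes constant on every part of the line that contributes to the
cohomology. What remains is built from Tate curves.

Several ideas are borrowed. We obtain tameness by making Tate periods
into $\ell$-th powers, as in \cite{BD}. We lift $W$ from a cover with
odd ramification indices, following Mestre \cite{Mestre} and Serre
\cite{Serre}, and we degenerate it in the manner that Fried
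\cite{Fried} names after Harbater and Mumford. The monodromy is
computed by Katz's middle convolution (\cite{Katz}, \cite{DR}). The
construction for $g=2$ is inspired by the twist of Shih \cite{Shih}.

Throughout, $\ell$ is an odd prime, and $\eps_F$ denotes the quadratic
character attached to $\sqrt F$.

\section{The Action of the Decomposition Group}

Let $k$ be a field of characteristic zero. By a \emph{local system}
over $k(x)$ we mean a continuous representation $L$ of $G_{k(x)}$ on a
finite-dimensional $\F_\ell$-vector space. It defines a lisse sheaf on
some open set $j\colon U\hookrightarrow\PP^1_k$, and we consider the
$G_k$-module
\[
H(L)=H^1(\PP^1_{\overline k},j_*L)
=\mathrm{Im}\bigl(H^1_c(U_{\overline k},L)\to H^1(U_{\overline k},L)\bigr).
\]
The \emph{drop} of an operator $A$ is the rank of $A-1$. The drop of
$L$ at a point of $\PP^1(\overline k)$ is that of its local monodromy.
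We shall use three standard facts: the Euler characteristic formula,
Poincar\'e duality, and base change for tamely ramified sheaves.
\begin{itemize}
\item[(H1)] If $L$ and its dual have no nonzero geometric invariants,
then $\dim H(L)$ is the sum of the drops minus $2\dim L$.
\item[(H2)] A perfect symmetric (resp.\ alternating) pairing
$L\times L\to\F_\ell(1)$ induces a perfect alternating (resp.\
symmetric) $G_k$-invariant pairing $H(L)\times H(L)\to\F_\ell$.
\item[(H3)] Let $B$ be a nonempty open subset of an affine space over
$\Q$, and let $L$ be lisse on the complement in $\PP^1_B$ of a divisor
that is finite \'etale over $B$. Then the $H(L_b)$ are the fibres $V_b$
of a representation $V$ of $\pi_1(B)$.
\end{itemize}
An $\F_\ell$-representation of such a group $\pi_1(B)$ will be called a
\emph{family}. Its \emph{geometric monodromy group} is the image of
$\pi_1(B_{\overline\Q})$.

We shall compute fibres over the field of Puiseux series
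$\Omega=\bigcup_n k((\tau^{1/n}))$, whose absolute Galois group is
$G_k$. Absolute values always refer to the $\tau$-adic valuation. A
disc $D=\{|x-a|\leq|b|\}$, with $a\in\Omega$ and $b\in\Omega^*$,
determines a Gauss valuation of $\Omega(x)$ with residue field $k(X)$,
where $X=(x-a)/b$. Its inertia group is trivial, since the value group
is divisible. Hence a local system $L$ over $\Omega(x)$ induces a local
system $L_D$ over $k(X)$.

Consider a finite set of discs which, together with any two members,
contains the smallest disc containing both. It defines a semistable
model of $\PP^1_\Omega$, whose special fibre is a tree of lines, one for
each disc. We call the set \emph{adapted} to $L$ if the ramification
points of $L$ specialize to distinct smooth points of this fibre.

\begin{lem}\label{Gluing}
For an adapted set of discs, each $L_D$ is unramified outside the nodes
and the specializations of the ramification points of $L$. At the
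latter it has the same local monodromy as $L$. The local monodromies on
the two branches at a node are mutually inverse. If none of the local
monodromies at the nodes has the eigenvalue $1$, then
\[
H(L)\simeq\bigoplus_D H(L_D)\qquad\text{as $G_k$-modules.}
\]
\end{lem}

\begin{proof}
The model and $L$ descend to $k((\tau^{1/n}))$ for some $n$. By
Abhyankar's lemma we may enlarge $n$ so that $L$ is unramified at the
generic points of the special fibre. By purity, $L$ is then lisse away
from the nodes and the closures of its ramification points. These
closures are \'etale over the base and $L$ is tame along them. So the
local monodromy is constant along them and, away from the nodes, the
complex of nearby cycles of $j_*L$ is $j_*L_D$, placed in degree zero
(cf.\ \cite{SGA7}, XIII, 2.1.11).

The Milnor fibre at a node is an annulus. Its fundamental group
$\widehat\Z(1)$ is identified, with opposite orientations, with the
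inertia groups of the two branches. The stalk of the nearby cycles is
the cohomology of this group with coefficients in $L$. If $1$ is not an
eigenvalue, this stalk vanishes, and so do the stalks of the sheaves
$j_*L_D$ at the node. The complex of nearby cycles is then the direct
sum of the $j_*L_D$, and proper base change concludes the proof.
\end{proof}

For a nonzero element $q$ of a field, let $\calK_q$ be the extension of
$\F_\ell$ by $\F_\ell(1)$ given by the Kummer class of $q$. The
$\ell$-torsion of a Tate curve with period $q$ is $\calK_q$. The next
lemma computes the summands that we shall meet.

\begin{lem}\label{Blocks}
\begin{itemize}
\item[(1)] Let $F\in k[X]$ be a squarefree cubic and $C$ the elliptic
curve $Y^2=F(X)$. Let $q\in k(X)^*$ have no zeros or poles other than
$\infty$ and the roots of $F$. Then there is a class
$\lambda\in k^*/k^{*\ell}$ such that
\[
H(\calK_{\lambda q}\otimes\eps_F)\simeq C[\ell]\oplus C[\ell](-1).
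\]
\item[(2)] Let $q=cX^n\prod_{i=1}^d(X-x_i)$, with $c\in k^*$, $n\in\Z$
and distinct $x_i\in k^*$. Let $c'\in k^*$ be such that every $c'x_i$
is a square. Then $H(\calK_q\otimes\eps_{c'X})\simeq\F_\ell^{\,d}$.
\end{itemize}
\end{lem}

\begin{proof}
(1) At the four ramification points the only eigenvalue is $-1$. Hence
$H$ coincides with $H^1(U_{\overline k},\cdot)$, the other cohomology
groups vanish, and we get an exact sequence
\[
0\to C[\ell]\to H(\calK_q\otimes\eps_F)\to C[\ell](-1)\to0 .
\]
Its class lies in $H^1(k,\End(C[\ell])(1))$. It depends additively on
$q$, because an exact functor preserves Baer sums.

By (H2) the middle term is a quadratic space, and $C[\ell]$ is a
maximal isotropic subspace of it. The isotropic complements form a
torsor under $\bigwedge^2C[\ell]=\F_\ell(1)$, which is the line of
scalars in $\End(C[\ell])(1)$. So the class of the sequence comes from
$H^1(k,\F_\ell(1))=k^*/k^{*\ell}$. For a constant $\lambda$ we have
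$H(\calK_\lambda\otimes\eps_F)=\calK_\lambda\otimes C[\ell](-1)$, whose
class is the image of $\lambda$. A suitable $\lambda$ therefore cancels
the class attached to $q$.

(2) Write $\eps=\eps_{c'X}$. The sheaf $j_*(\calK_q\otimes\eps)$
vanishes at $0$ and $\infty$. On $\mathbb G_m$ it contains $\eps(1)$,
and the quotient is $\eps$ extended by zero at the points $x_i$. Since
$H^*_c(\mathbb G_{m,\overline k},\eps)=0$, the group in question is the
sum of the stalks of $\eps$ at the $x_i$. These are trivial
$G_k$-modules.
\end{proof}

We write $\Omega_p$ for $\Omega$ when $k=\Q_p$.

\begin{defn}
A family $V$ over $B$ is \emph{cyclotomic at $p$} if there is a point
$b\in B(\Omega_p)$ such that the extension of $\Q_p$ cut out by $V_b$
is $\Q_p(\zeta_\ell)$.
\end{defn}

\begin{prop}\label{Specialization}
Let $V$ be a family over $B$ with geometric monodromy group $\Gamma$.
\begin{itemize}
\item[(1)] If $V$ is cyclotomic at $p$, then $V_b$ cuts out
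$\Q_p(\zeta_\ell)$ for all $b$ in a nonempty open subset of $B(\Q_p)$.
\item[(2)] Assume that $V$ is cyclotomic at every prime of a finite set
$S$, and let $F$ be a number field. Then there is $b\in B(\Q)$ such
that the image of $G_F$ on $V_b$ contains $\Gamma$, and the field cut
out by $V_b$ has completion $\Q_p(\zeta_\ell)$ at every $p\in S$.
\end{itemize}
\end{prop}

\begin{proof}
Let $M$ be the $G_{\Q_p}$-module $V_b$ of the definition. The scheme of
isomorphisms from $M$ to $V$ is finite \'etale over $B_{\Q_p}$, and it
has a point over some field $\Q_p((\tau^{1/n}))$. Now $\Q_p$ is
existentially closed in its field of Laurent series (Proposition 1.1 of
\cite{Pop}), so this scheme has a $\Q_p$-point. An \'etale map is open
on $\Q_p$-points, and (1) follows.

The points of $B(\Q)$ at which the image of $G_F$ does not contain
$\Gamma$ form a thin set. The complement of a thin subset of $\Q^n$ is
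dense in $\prod_{p\in S}\Q_p^n$ (see Chapter 3 of \cite{Serre} for both
facts). Together with (1), this gives (2).
\end{proof}

\section{Image of the Representation}

We shall bound the geometric monodromy group from below by moving one
branch point of a quadratic twist. The following lemma is a form of the
middle convolution (cf.\ \cite{Katz}, \cite{DR}). We include the
calculation, since we need it modulo $\ell$ and for subsets of the
generators.

Let $L$ be an orthogonal local system on
$\C\setminus\{x_1,\dots,x_N\}$ with $\dim L\geq2$. Let $A_1,\dots,A_N$
be its monodromy operators along a standard system of loops, whose
product is a loop around $\infty$. We call this tuple \emph{admissible}
if it generates an absolutely irreducible group and $-A_1\cdots A_N$
does not have the eigenvalue $1$.

\begin{lem}\label{Convolution}
Assume that $(A_1,\dots,A_N)$ is admissible, and put $P_i=(A_i-1)L$. As
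$t$ varies, the monodromy group of the symplectic space
$V=H(L\otimes\eps_{x-t})$ is generated by operators $R_1,\dots,R_N$
with the following properties.
\begin{itemize}
\item[(1)] The quotient $V/V^{R_i}$ is isomorphic to $P_i$, with $R_i$
acting as $-A_i$.
\item[(2)] The space $V$ is absolutely irreducible.
\item[(3)] If a subtuple $(A_i)_{i\in I}$ is admissible, then
$U=\sum_{i\in I}(R_i-1)V$ is nondegenerate of dimension
$\sum_{i\in I}\dim P_i$, and the $R_i$ with $i\in I$ act absolutely
irreducibly on it.
\end{itemize}
\end{lem}

\begin{proof}
Let $\alpha_0,\alpha_1,\dots,\alpha_N$ be standard loops around
$t,x_1,\dots,x_N$. Since $\alpha_0$ acts as $-1$, every cohomology
class has a unique cocycle $z$ with $z(\alpha_0)=0$. The class lies in
$V$ if and only if $v_i=z(\alpha_i)\in P_i$ for all $i$, there being no
condition at $\infty$. Thus $V=\bigoplus P_i$.

Moving $t$ around $x_i$ acts on the loops by Artin's formulas for a
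pure braid. It conjugates $\alpha_0$ by $\alpha_0\alpha_i$, conjugates
$\alpha_i$ by $\alpha_0$, conjugates $\alpha_j$ by
$\alpha_0\alpha_i\alpha_0^{-1}\alpha_i^{-1}$ for $0<j<i$, and fixes
$\alpha_j$ for $j>i$. On the new loops $z$ takes the respective values
$-2v_i$, $-v_i$, $v_j+2(A_j-1)v_i$ and $v_j$. After subtracting the
coboundary of $v_i$ we find $R_i(v)=v+\varphi_i(v_i)$, where
\[
\varphi_i(u)_j=\begin{cases}(A_j-1)u& j<i,\\ -(A_i+1)u& j=i,\\
(1-A_j)u& j>i.\end{cases}
\]
A nonzero vector in the kernel of $\varphi_i$ would span a stable line
of $L$. So $\varphi_i$ is injective and $V^{R_i}=\{v_i=0\}$, which
gives (1).

For (2), extend scalars to $\overline\F_\ell$. Let $M\neq0$ be a stable
subspace of $V$, with projections $M_i\subset P_i$. From
$\varphi_i(M_i)\subset M$ we get $(A_j-1)M_i\subset M_j$ for all $i,j$.
Hence $\sum M_i$ is a nonzero stable subspace of $L$. It equals $L$,
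and so $M_j=P_j$ for all $j$. It follows that $M$ contains
$\sum(R_i-1)V=(\bigcap V^{R_i})^\perp=V$.

In (3), $U^\perp$ is the kernel of the projection
$V\to\bigoplus_{i\in I}P_i$. The $R_i$ with $i\in I$ act on the
quotient by the formulas attached to the subtuple. By (2) this quotient
is absolutely irreducible, and so is its dual $U$. The subspace
$U\cap U^\perp$ consists of fixed vectors, and therefore vanishes.
\end{proof}

We need two classification results. The first says that an irreducible
subgroup of $\Sp_{2g}(\F_\ell)$ generated by transvections is the whole
group (\cite{McL}, \cite{ZS}). It has the following well-known
consequence (cf.\ \cite{ADW}).

\begin{lem}\label{Transvections}
Let $\Gamma\subset\Sp(V)$ be irreducible and contain a transvection.
Then $V=V_1\oplus\dots\oplus V_n$, where the $V_i$ have dimension at
least $2$, are stable under all transvections of $\Gamma$, and are
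permuted transitively by $\Gamma$. If $n=1$, then $\Gamma=\Sp(V)$.
\end{lem}

\begin{proof}
The transvections of $\Gamma$ generate a normal subgroup. By Clifford's
theorem $V$ is a sum of nontrivial irreducible modules $V_i$ for it.
Each transvection acts nontrivially on exactly one $V_i$. So the $V_i$
have dimension at least $2$ and are pairwise non-isomorphic, and
$\Gamma$ permutes them transitively. The last assertion is the result
just quoted.
\end{proof}

The second result is due to Mitchell \cite{Mitchell}; see also Tables
8.12 and 8.13 of \cite{BHR}.

\begin{thm}\label{Mitchell}
Let $\ell\geq5$. A proper irreducible subgroup of $\Sp_4(\F_\ell)$
satisfies one of the following assertions.
\begin{itemize}
\item[(1)] It preserves a decomposition of $\overline\F_\ell^{\,4}$
into two planes, possibly exchanging them.
\item[(2)] It lies in a subgroup $\SL_2(\F_\ell)$, $2.\mathfrak A_6$ or
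$2.\mathfrak A_7$ with centre $\{\pm1\}$.
\item[(3)] Over $\overline\F_\ell$ it lies in $2^{1+4}_-.\mathfrak S_5$
or in $2.\mathfrak S_6$, acting through the reduction of a faithful
irreducible complex representation of degree $4$.
\end{itemize}
\end{thm}

\begin{prop}\label{TwoGenerators}
Let $R,R'\in\Sp_4(\F_\ell)$ generate an absolutely irreducible group.
Assume that each of them is the identity on a plane and has minimal
polynomial $X^2-X+1$ on a complementary plane. Then they generate
$\Sp_4(\F_\ell)$.
\end{prop}

\begin{proof}
Let $\ell\geq5$. We rule out the assertions of Theorem \ref{Mitchell}.
Both generators have trace $3\neq0$, so neither exchanges two
complementary planes. In case (1) the group would thus be reducible
over $\overline\F_\ell$. The groups in (2) have $-1$ as their only
involution, whereas $R^3$ is a noncentral involution.

In case (3) the complex character $\psi$ satisfies $\psi(R)=3$, because
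$R$ has order $6$, prime to $\ell$. On the normalizer of an
extraspecial $2$-group, every nonzero value of $|\psi|^2$ is a power of
$2$. An element of order $6$ of $\mathfrak S_6$ has a centralizer of
order $6$, so column orthogonality in $2.\mathfrak S_6$ and in
$\mathfrak S_6$ gives $|\psi(R)|^2\leq12-6$. Both possibilities are
excluded.

If $\ell=3$, then $R^2$ and $R'^2$ are transvections. The square of an
element exchanging two complementary planes has even drop. So $n=1$ in
Lemma \ref{Transvections}.
\end{proof}

\section{Explicit Construction}

We now build families with values in $\Sp_{2g}(\F_\ell)$ that have full
geometric monodromy and are cyclotomic at every prime. The first four
subsections deal with $g\geq4$, and the last one with $g=2$.

\subsection{A binary tetrahedral cover}

Let $T\simeq\SL_2(\F_3)$ be the group of Hurwitz units, a double cover
of $\mathfrak A_4$. Reduction modulo $\ell$ embeds it in
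$\SL_2(\F_\ell)$ as an absolutely irreducible subgroup. Its elements of
order $6$ have trace $1$, and those of order $4$ have trace $0$.

\begin{prop}\label{Tetrahedral}
There are roots $n_\pm=1\pm6s/\sqrt{-3}+O(s^2)$ of a quadratic
polynomial over $\Q(s)$, and a local system $W$ over $\Q(s)(x)$ with
image $T$, that have the following properties.
\begin{itemize}
\item[(1)] $W$ ramifies exactly at the roots of $(x^2-n_+)(x^2-n_-)$,
with local monodromy of order $6$.
\item[(2)] Every standard system of loops contains a loop around a root
of $x^2-n_+$ and a loop around a root of $x^2-n_-$ whose monodromies
generate $T$ and have a product of order $4$.
\item[(3)] If $s=\lambda\tau\in\Omega$ with $\lambda\in k^*$, there is
$\kappa\in k^*$ such that $W_D=\eps_\kappa\oplus\eps_\kappa$ for every
disc $D$ containing $D_0=\{|x|\leq1\}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\sigma$ be the M\"obius transformation of the $u$-line that
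permutes $1,(1+s)^2,(1-s)^2$ cyclically. In the coordinate $v$ given by
$u=1+2sv$, it reduces modulo $s$ to $v\mapsto(1+v)/(1-3v)$. This map
has the fixed points $\pm1/\sqrt{-3}$ and the orbit
$\{\infty,-1/3,1/3\}$. Hence the fixed points of $\sigma$ are
$u_\pm=1\pm2s/\sqrt{-3}+O(s^2)$, and $u=0$ and $u=\infty$ lie in two
different free orbits. The function $N=u\,\sigma(u)\,\sigma^2(u)$
therefore defines a cyclic cubic cover, branched at $n_\pm=u_\pm^3$.

The field $M=\Q(s)(\sqrt u,\sqrt{\sigma(u)},\sqrt{\sigma^2(u)})$ is a
regular Galois extension of $\Q(s)(N)$ with group $C_2\wr C_3$. Let $x$
be the product of the three square roots, so that $x^2=N$. Then
$M/\Q(s)(x)$ has group $\mathfrak A_4$. The inertia groups over
$N=0,\infty$ change the sign of a single square root, and so they meet
$\mathfrak A_4$ trivially. Thus $M/\Q(s)(x)$ is branched only at
$x^2=n_\pm$, with index $3$. Its fibre over $x=1-s^2$ contains the
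rational point $(1,1+s,1-s)$, and so it is totally split.

The obstruction to lifting this cover to $T$ lies in
$\mathrm{Br}(\Q(s)(x))[2]$. It is unramified on $\PP^1_{\Q(s)}$,
because the inertia groups have odd order. Hence it is constant, and
the split fibre shows that it is zero. Choose a lift. After twisting by
$\eps_F$ for a suitable $F\in\Q(s)[x]$, we get a lift $W$ that
satisfies (1) at all finite points.

Now let $s=\lambda\tau$. For the Gauss valuation of $\{|u|\leq1\}$ we
have $\sigma(u)\equiv\sigma^2(u)\equiv1$, and so $N\equiv u$. It
follows that the Gauss valuation of $D_0$ splits completely in the
$\mathfrak A_4$-cover. Hence $W_{D_0}=\eta\oplus\eta$ for a quadratic
character $\eta$ of $G_{k(x)}$. Apply Lemma \ref{Gluing} to the discs
$D_0$ and
\[
D_\pm=\{|x\mp1|\leq|\tau|\}.
\]
Each of $D_\pm$ contains two branch points. So $\eta$ is unramified
outside $\pm1,\infty$, and its local monodromy at $1$ or $-1$ is a
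product $ww'$ of two elements of order $6$. This product is not $-1$,
since $-w^{-1}$ has order $3$. Thus $\eta$ is unramified on the affine
line, and therefore constant.

In particular $W$ is unramified at $\infty$, which completes (1). It is
then constant on the henselization of the model attached to $D_0$ at
the point $\infty$ of the special fibre. The Gauss valuations of the
larger discs are centred at this point, and (3) follows.

Finally, the four monodromy operators generate a nonabelian group, and
each of them generates its own centralizer in $T$. So some $w$
belonging to $x^2-n_+$ fails to commute with some $w'$ belonging to
$x^2-n_-$. Their images in $T/Q_8\simeq C_3$ are the local monodromies
of the cubic cover $N$ at its two branch points, and so they are
mutually inverse. Hence $ww'\in Q_8\setminus\{\pm1\}$, which implies
(2).
\end{proof}

\subsection{The family}\label{Family}

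Let $g\geq4$, and write $g=4m+d$ with $m\geq1$ and $0\leq d\leq3$. We
introduce a parameter $\gamma$ and replace $W$ by its pullback under
$x\mapsto x/(1+\gamma x)$. Put
\[
\nu_\pm=\frac{n_\pm}{1-n_\pm\gamma^2},\qquad
\delta=\frac{(\nu_+-\nu_-)^2}{4},\qquad
\beta_0=x^2-\frac{\nu_++\nu_-}{2}(1+2\gamma x).
\]
The branch points of $W$ are now the roots of
\[
h=\prod_\pm\bigl(x^2-\nu_\pm(1+2\gamma x)\bigr)
=\beta_0^2-\delta(1+2\gamma x)^2 .
\]
With two more parameters $c_2,c_3$, define
$\beta=\beta_0+\frac\delta2(c_2\gamma^2+c_3\gamma^3x)$ and
\begin{equation}\label{r}
r=\frac{\beta^2-h}{\delta}
=(1+2\gamma x)^2+(c_2\gamma^2+c_3\gamma^3x)\,\frac{\beta+\beta_0}{2}.
\end{equation}
We impose $c_3=0$ if $d\leq2$, also $c_2=-4$ if $d\leq1$, and also
$\gamma=0$ if $d=0$. Then $r$ has degree at most $d$. Let $f$ be a
polynomial of degree $2m-1$, and set
\[
E\colon\ f(x)\,y^2=z^3-27h(x)z+54h(x)\beta(x),\qquad
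L=E[\ell]\otimes W .
\]
The invariants of $E$ satisfy
\begin{equation}\label{Invariants}
j(E)=-\frac{1728\,h}{\delta r},\qquad
-\frac{c_4(E)}{c_6(E)}=\frac1{36\beta f},
\end{equation}
and its discriminant is a constant multiple of $h^2rf^6$.

Consider the affine space whose coordinates are $s$, the coefficients
of $f$, and those of $\gamma,c_2,c_3$ that remain free. Let $B$ be the
open subset where the $\nu_\pm$ are finite, $\delta\neq0$, $\deg r=d$,
$\deg f=2m-1$ and $hrf$ is squarefree. We also remove the finitely many
values of $s$ at which $W$ does not specialize well. The proof of
Proposition \ref{Ramification} will show that $B$ is not empty.

At a point of $B$ the ramification of $L$ is as follows.
\[
\begin{array}{l|cccc}
&\text{roots of }h&\text{roots of }r&\text{roots of }f&\infty\\ \hline
\text{number of points}&4&d&2m-1&1\\
\text{fibre of }E&\mathrm{II}&\mathrm I_1&\mathrm I_0^*&\mathrm I_{4-d}^*\\
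\text{drop of }L&2&2&4&4
\end{array}
\]
Only the first column needs comment. There the monodromy $A$ is a
tensor product of two nonscalar elements of $\SL_2(\F_\ell)$ of trace
$1$. If $\ell\geq5$, it is semisimple with eigenvalues
$1,1,\zeta_3,\zeta_3^{-1}$. If $\ell=3$, it is unipotent with Jordan
blocks of sizes $3$ and $1$. In both cases $(A-1)L$ is a plane on which
$A$ has minimal polynomial $X^2+X+1$.

The Weil pairing and the determinant of $W$ give a symmetric pairing
$L\times L\to\F_\ell(1)$. By (H1)--(H3), $V=H(L)$ is a symplectic
family over $B$ of dimension
\[
8+2d+4(2m-1)+4-8=2g .
\]
Thus the whole of $\pi_1(B)$ acts through $\Sp_{2g}(\F_\ell)$.

\subsection{Control of the ramification}

Fix a prime $p$, which may be $2$, $3$ or $\ell$. Let $C/\Q_p$ be the
Tate curve with period $p^{4\ell}$. Then
\begin{equation}\label{TateCurve}
C[\ell]\simeq\F_\ell(1)\oplus\F_\ell .
\end{equation}
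All points of order $2$ of $C$ are rational, and one of them is twice a
rational point. So $C$ has an equation
\[
Y^2=F(X)=X(X+1)(X+a^2),\qquad a\in\Q_p .
\]

\begin{prop}\label{Ramification}
There is a point $b\in B(\Omega_p)$ such that
\[
V_b\simeq\F_\ell(1)^{2m}\oplus\F_\ell^{\,4m+2d}\oplus\F_\ell(-1)^{2m}.
\]
In particular, $V$ is cyclotomic at every prime.
\end{prop}

\begin{proof}
Let $\lambda_0,\dots,\lambda_{m-1}\in\Q_p^*$ be constants, to be chosen
below. Put $s=\lambda_0\tau$, and take $\kappa$ as in Proposition
\ref{Tetrahedral}(3). Set $X_0=(x-1)/2$ and
$X_i=\tau^ix/(2\lambda_i^2)$ for $0<i<m$, and let
\[
f=\kappa\,(X_0+a^2)\prod_{i=1}^{m-1}(1+X_i)(1+X_i/a^2).
\]
If $d>0$, let $b_i=4i^2/(1^2+\dots+d^2)$ for $1\leq i\leq d$, and put
$\gamma=-2b_1\tau^m$ and $X_m=\gamma x$. Since $\sum b_i=4$, we can
choose $c_2,c_3\in\Q$, subject to the conditions imposed above, so that
\[
1+4X+(4+c_2)X^2+c_3X^3=\prod_{i=1}^d(1+b_iX).
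\]
By \eqref{r}, this is the reduction of $r$ as a polynomial in $X_m$.
The substitution $x\mapsto x/(1+\gamma x)$ reduces to the identity, so
Proposition \ref{Tetrahedral}(3) remains valid for the new $W$.

Consider the discs $D_\pm$ and $D_i=\{|X_i|\leq1\}$, where $D_m$ is
omitted if $d=0$. The $D_i$ form a chain, and $D_\pm$ are attached to
$D_0$ at $X_0=0,-1$. The roots of $h$ specialize to $D_\pm$, those of
$f$ to $D_0,\dots,D_{m-1}$, those of $r$ to $D_m$, and $\infty$ to the
last disc of the chain. They go to distinct smooth points. So the
parameters define a point $b\in B(\Omega_p)$, and the set of discs is
adapted to $L$.

The leading term of $\delta$ is $-12\lambda_0^2\tau^2$. By
\eqref{Invariants}, we have $|j(E)|>1$ at the Gauss valuation of each
$D_i$. Over the completion, $E$ is then the twist by $\beta f$ of a
Tate curve, whose period has the same leading term as $1/j(E)$ (cf.\
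\cite{Silverman}, V.5). Write $X=X_i$ on $D_i$. Powers of $\tau$ and
principal units are both squares and $\ell$-th powers, so we may ignore
them. We find the following values.
\[
\begin{array}{l|cc}
&\text{period }q_i&\beta f/\kappa\text{ modulo squares}\\ \hline
i=0&\lambda_0^2\,(48X(X+1))^{-2}&F(X)\\
0<i<m&\lambda_0^2\lambda_i^{-8}\,(48X^2)^{-2}&F(X)\\
i=m&\text{const}\cdot X^{-4}\prod_j(1+b_jX)&-b_1X
\end{array}
\]
The twist by $\kappa$ cancels against
$W_{D_i}=\eps_\kappa\oplus\eps_\kappa$. Hence $L_{D_i}$ is the sum of
two copies of $\calK_{q_i}\otimes\eps_F$ for $i<m$, and of two copies
of $\calK_{q_m}\otimes\eps_{-b_1X}$ for $i=m$.

Every node is a branch point of $\eps_F$ on some $D_i$ with $i<m$, so
the only eigenvalue there is $-1$. By Lemma \ref{Gluing}, $V_b$ is the
direct sum of the following contributions.
\begin{itemize}
\item Each $L_{D_\pm}$ has three ramification points, with drops
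$2,2,4$. The drop $4$ excludes invariants and coinvariants, and (H1)
gives $H(L_{D_\pm})=0$.
\item Since $\ell$ is odd, we can choose first $\lambda_0$ and then the
other $\lambda_i$ so that the constant factors of $q_0,\dots,q_{m-1}$
lie in any prescribed classes modulo $\ell$-th powers. We take the
classes provided by Lemma \ref{Blocks}(1). Then each of
$D_0,\dots,D_{m-1}$ contributes two copies of
$C[\ell]\oplus C[\ell](-1)$.
\item At $X=-1/b_j$ the function $-b_1X$ takes the value $1/j^2$. By
Lemma \ref{Blocks}(2), $D_m$ contributes $\F_\ell^{\,2d}$.
\end{itemize}
The result follows from \eqref{TateCurve}.
\end{proof}

\subsection{Control of the image}

\begin{prop}\label{Image}
The geometric monodromy group of $V$ is $\Sp_{2g}(\F_\ell)$.
\end{prop}

\begin{proof}
We work over $\C$. Write $f=(x-t)f_1$ and let only $t$ vary. Then
$L=L_1\otimes\eps_{x-t}$, where $L_1$ is defined with $f_1$ in place of
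$f$ and has unipotent monodromy at $\infty$. We first look for an
admissible pair among the monodromy operators of $L_1$.

Suppose for a moment that $\gamma=0$ and $f_1=1$. Then
$h=\beta^2-\delta$, and the elliptic curve is pulled back from the
$\beta$-line. There it has fibres of type II at $\beta=\pm\sqrt\delta$
and a fibre of type $\mathrm I_2^*$ at $\infty$. Take two standard paths
from $\beta(0)$ to $\pm\sqrt\delta$, and let $e,e'\in\SL_2(\F_\ell)$ be
the corresponding monodromies. They have trace $1$, and $-ee'$ is a
transvection. Their commutator has trace $1+1+4+2-2=6\neq2$. So they
generate an irreducible group containing a transvection, which must be
$\SL_2(\F_\ell)$.

The two paths lift to four paths from $x=0$. The monodromy of $E[\ell]$
is $e$ at both roots of $x^2-n_+$, and $e'$ at both roots of $x^2-n_-$.
Choose $w,w'$ as in Proposition \ref{Tetrahedral}(2). The group
generated by $(e,w)$ and $(e',w')$ maps onto both factors of
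$\SL_2(\F_\ell)\times T$. It contains $(ee',ww')^4$, whose components
are a transvection and the identity. Hence it is the whole product, and
it acts absolutely irreducibly on $E[\ell]\otimes W$. The eigenvalues
of $-ee'\otimes ww'$ have order $4$. So the pair
$(e\otimes w,\,e'\otimes w')$ is admissible.

Now take a point of $B(\C)$ near these values of $s$ and $\gamma$, with
the roots of $rf_1$ outside a large disc containing the four paths. On
that disc $L_1$ is a small deformation of the local system just
considered, so it has the same monodromy. Complete the four paths to a
standard system. The resulting tuple is admissible, and it contains the
admissible pair above.

Let $\Gamma$ be the group generated by the operators $R_i$ of Lemma
\ref{Convolution}. By parts (1) and (3) of that lemma, the two
operators belonging to the pair act on a nondegenerate subspace $U$ of
dimension $4$, and there they satisfy the hypotheses of Proposition
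\ref{TwoGenerators}. They fix $U^\perp$ pointwise. Hence $\Gamma$
contains $\Sp(U)$, and in particular it contains transvections.

Since $\Gamma$ is irreducible, Lemma \ref{Transvections} gives a
decomposition $V=\bigoplus V_i$. Each $V_i$ is stable under $\Sp(U)$,
so one of them contains $U$, and all of them have dimension at least
$4$. An element that permutes $n$ of the $V_i$ cyclically has drop at
least $4(n-1)$. But the generators belonging to the roots of $hr$ have
drop $2$. Those belonging to the roots of $f_1$ have drop $4$ and
satisfy $(R_i-1)^2=0$, so their order is $\ell\geq3$. Thus every
generator preserves each $V_i$. There is only one summand, and
$\Gamma=\Sp(V)$.
\end{proof}

\subsection{A family of dimension four}

For $g=2$ we replace $E[\ell]\otimes W$ by a dihedral local system with
multiplier $\chi$.

\begin{prop}\label{GenusTwo}
Let $\ell\equiv7\pmod{12}$. There is a family with values in
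$\Sp_4(\F_\ell)$ that has geometric monodromy group $\Sp_4(\F_\ell)$
and is cyclotomic at every prime.
\end{prop}

\begin{proof}
The function $w(u)=(u^3-9u)/(3u^2-3)$ defines a cyclic cubic cover over
$\Q$, with group generated by $u\mapsto(u-3)/(u+1)$. It is branched at
$w=\pm\sqrt{-3}$ and totally split at $w=\infty$. As
$\ell\equiv1\pmod3$, it gives a cubic character $\theta_0$ with values
in $\F_\ell^*$. Take parameters $v_0,v_1,t$, and put
\[
v=v_0+v_1w,\qquad \iota(v)=-\ell/v,\qquad x=v+\iota(v).
\]
On the $v$-line consider the character
\[
\theta=\theta_0\cdot(\iota^*\theta_0)^{-1}\cdot\eps_{v(1-tx)}\cdot
\chi^{(\ell+1)/4},
\]
and let $L$ be the local system that it induces on the $x$-line. It
preserves a hyperbolic quadratic form up to a multiplier, namely the
corestriction of $\theta$. As $\ell\equiv3\pmod4$, this multiplier is
\[
\eps_{-\ell}\cdot\chi^{(\ell+1)/2}=\chi^{(\ell-1)/2+(\ell+1)/2}=\chi .
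\]
Let $B$ be the set of parameters for which the five ramification points
of $L$ are distinct. The local monodromies are two reflections, two
rotations of order $3$, and $-1$ at $x=1/t\in\PP^1$. By (H1)--(H3),
$V=H(L)=H(\theta)$ is a family with values in $\Sp_4(\F_\ell)$.

To find the geometric monodromy, move one of the points of order $3$ to
$\infty$ and let $t$ vary. Up to a quadratic character of the base,
which is harmless because $\Sp_4(\F_\ell)$ is perfect, we are in the
situation of Lemma \ref{Convolution}. The tuple consists of two
reflections and a rotation of order $3$, and it is admissible. We get
an irreducible group generated by two transvections and an element of
trace $3$. No generator has trace $0$, so none exchanges two
complementary planes. By Lemma \ref{Transvections} the group is
$\Sp_4(\F_\ell)$.

Now fix $p$, and take $(v_0,v_1,t)=(\tau,b\tau,0)$, where $b\in\Q_p$
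and $b(1+3b^2)\neq0$. The discs $\{|v|\leq|\tau|^{\pm1}\}$ are adapted
to $\theta$, and the monodromy at the node is $-1$. By Lemma
\ref{Gluing} the fibre of $V$ is
\[
V'_b=\bigl(M_+\oplus M_-\otimes\eps_{-\ell}\bigr)\otimes\chi^{(\ell+1)/4},
\qquad M_\pm=H(\theta_0^{\pm1}\eps_{1+bw}).
\]
By Proposition \ref{Specialization}(1), it suffices to show that the
family $V'$ over the $b$-line is cyclotomic at $p$.

The $M_\pm$ are the two eigenspaces of an automorphism of order $3$ on
the cohomology of the genus $2$ curve $y^2=1+b\,w(u)$. Over $\Q((b))$
this curve reduces to two rational lines meeting at three rational
nodes. The nodes have thickness $2$, and the automorphism permutes them
cyclically. The Jacobian is therefore uniformized by a split torus,
with an invariant symmetric period pairing
$q\colon\Lambda\times\Lambda\to\Q((b))^*$ on the first homology
$\Lambda$ of the dual graph (see Chapter VI of \cite{GP}).

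The lattice $\Lambda$ is generated by cyclically permuted elements
$e_1,e_2,e_3$ with sum zero. So $q(e_i,e_j)=Q^{-1}$ for $i\neq j$ and
$q(e_i,e_i)=Q^2$, for a single series $Q=cb^2+\cdots$ with $c\in\Q^*$.
Put $b=\lambda\tau$, where $c\lambda^2$ is an $\ell$-th power. Then all
the periods are $\ell$-th powers in $\Omega_p$. The automorphism has
eigenvalues $\zeta_3^{\pm1}$ on $\Lambda/\ell\Lambda$, so each $M_\pm$
is isomorphic to $\F_\ell\oplus\F_\ell(-1)$. Hence $V'_b$ cuts out
$\Q_p(\zeta_\ell)$.
\end{proof}

\section{Main Result}

We can now specialize our families. Case (c) below is essentially
contained in \cite{Bisatt} and \cite{BD}. We include it so that the
statement also covers the theorem of \cite{AV}.

\begin{thm}\label{Main}
Let $\ell$ be an odd prime, let $g\geq1$, and let $G$ be a group with
\[
\Sp_{2g}(\F_\ell)\subset G\subset\GSp_{2g}(\F_\ell).
\]
Assume that one of the following conditions holds:
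\begin{itemize}
\item[(a)] $g\geq4$;
\item[(b)] $g=2$ and $\ell\equiv7\pmod{12}$;
\item[(c)] the index of $G$ in $\GSp_{2g}(\F_\ell)$ is odd.
\end{itemize}
Then, for every finite set $S$ of primes, there are infinitely many
tamely ramified Galois extensions of $\Q$ with Galois group $G$ whose
completion at each $p\in S$ is $\Q_p(\zeta_\ell)$.
\end{thm}

\begin{proof}
Enlarge $S$ so that it contains the primes dividing the order of $G$.
An extension with group $G$ is tame at every prime outside $S$, since
the wild inertia group at $p$ is a pro-$p$-group. As
$\Q_p(\zeta_\ell)/\Q_p$ is tame, it suffices to obtain the stated group
and completions. Let $n$ be the index of $G$. Then $G$ consists of the
elements whose multiplier is an $n$-th power.

Suppose that $n$ is even, so that (a) or (b) holds. Then
$G=\Sp_{2g}(\F_\ell)\cdot Z$ for a group of scalars $Z$. Take a prime
that splits completely in the field generated by $\zeta_{\ell-1}$ and
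the $(\ell-1)$-th roots of the elements of $S$. A Dirichlet character
modulo this prime gives a surjection $\psi\colon G_\Q\to Z$ that is
trivial on the decomposition groups at $S$. Let $F$ be any number field
containing the field cut out by $\psi$.

By Propositions \ref{Ramification} and \ref{Image} in case (a), and by
Proposition \ref{GenusTwo} in case (b), we may apply Proposition
\ref{Specialization}(2). We obtain a representation
$\rho\colon G_\Q\to\Sp_{2g}(\F_\ell)$ that is surjective on $G_F$ and
cuts out $\Q_p(\zeta_\ell)$ at every $p\in S$. Then $\rho\otimes\psi$
has image $G$ and the same behaviour at $S$.

Suppose that $n$ is odd. Consider the family
$H(\eps_P)\otimes\chi^{(n+1)/2}$, where $P$ runs over the squarefree
polynomials of degree $2g+1$. Its multiplier is $\chi^n$. Its geometric
monodromy group is $\Sp_{2g}(\F_\ell)$, because the integral monodromy
of the curves $y^2=P(x)$ contains the congruence subgroup of level $2$
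\cite{ACampo}. For
\[
P=x\prod_{i=1}^g(1+\tau^ix)(1+\tau^ix/a^2),
\]
Lemma \ref{Gluing}, applied to the discs $\{|\tau^ix|\leq1\}$, gives
$H(\eps_P)\simeq C[\ell](-1)^g$. So the family is cyclotomic at every
prime. For any number field $F$, Proposition \ref{Specialization}(2)
provides a representation with image $G$ and the required completions.

In both cases the image of $G_F$ contains $\Sp_{2g}(\F_\ell)$, so the
field obtained is not contained in $F$. Taking $F$ to contain the
fields already found, we get infinitely many of them.
\end{proof}

Subfields of tame fields are tame, and so we may pass to quotients.

\begin{cor}
Let $\ell$ be an odd prime and $g\geq4$, or let $\ell\equiv7\pmod{12}$
and $g=2$. Then $\Sp_{2g}(\F_\ell)$ and the simple group
$\PSp_{2g}(\F_\ell)$ are Galois groups of tamely ramified extensions of
$\Q$. These extensions can be chosen to be unramified at any given
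finite set of primes different from $\ell$.
\end{cor}

\begin{rem}\label{Open}
One would like to solve Problem \ref{Birch} for all these groups $G$,
with no condition on $g$. We have not achieved this. For odd $\ell$,
the cases not covered are those of even index with $g=1$, with $g=3$,
or with $g=2$ and $\ell\not\equiv7\pmod{12}$. The bound $g\geq4$
reflects the proof of Proposition \ref{Ramification}, where the disc
$D_0$ alone contributes a space of dimension $8$. The case $g=1$
includes $\SL_2(\F_\ell)$, which is known to be a Galois group over
$\Q$ for only a few primes $\ell$, even with no condition on the
ramification (cf.\ \cite{Karabiyik}).
\end{rem}

\section{Example}

Let us write out the family of Section \ref{Family} for $g=4$. Here
$m=1$, $d=0$ and $\gamma=0$. The fixed points of $\sigma$ are
\[
u_\pm=\frac{s^3-3s\mp2\sqrt{-3}}{s\mp2\sqrt{-3}},
\]
and we have
\[
h=(x^2-u_+^3)(x^2-u_-^3),\qquad \beta=x^2-\frac{u_+^3+u_-^3}{2}.
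\]
The family has three parameters $s,\kappa,t$, and the elliptic curve is
\[
E\colon\ \kappa(x-t)\,y^2=z^3-27hz+54h\beta .
\]
Its singular fibres are four of type II, one of type $\mathrm I_0^*$
and one of type $\mathrm I_4^*$, so it defines a K3 surface. Neither
this surface nor the binary tetrahedral cover depends on $\ell$.

Take $\ell=7$. The primes dividing the order of $\GSp_8(\F_7)$ are
\[
2,\ 3,\ 5,\ 7,\ 19,\ 43,\ 1201 .
\]
For each of them, Propositions \ref{Ramification} and
\ref{Specialization}(1) give a nonempty open subset of $\Q_p^3$. Let
$(s,\kappa,t)\in\Q^3$ lie in these seven open sets and outside the thin
set of Proposition \ref{Specialization}(2). Then $H(E[7]\otimes W)$
cuts out a tame extension of $\Q$ with group $\Sp_8(\F_7)$. Its
ramification index at $7$ is $6$, and it is unramified at the other six
primes.

The prime $7$ also satisfies condition (b). So, besides the group
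$\GSp_4(\F_7)$ treated as an example in \cite{AV}, the groups
$\Sp_4(\F_7)$ and $\PSp_4(\F_7)$ have tame realizations over $\Q$.

\end{document}
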